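\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title{\bf Integer Points in Three Dimensions\\ Have Easy Minimum Spanning Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study exact proximity problems for points in $\R^3$ whose
coordinates are integers of absolute value at most $U$.  We show that
for every $\e>0$, the Euclidean minimum spanning tree of $n$ such
points can be computed deterministically in $O(nU^\e)$ time.  For
coordinates with $O(\log n)$ bits, the running time is $O(n^{1+\e})$;
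the best previous bound was $O(n^{4/3})$.  We also build, in
$O(nU^\e)$ time and space, a data structure that answers exact nearest
neighbor queries in $O(U^\e)$ time.  Both results follow from a
covering theorem for near-contacts between points and supporting
hyperplanes in $\R^4$.  The same theorem is false one dimension higher.
\end{abstract}

\section{Introduction}

In the plane, minimum spanning trees and nearest neighbors can be found
efficiently by first building the Delaunay triangulation or Voronoi
diagram \cite{sh}.  In $\R^3$, these structures can have quadratic
size.  Erickson \cite{e-nice} showed that even evenly spaced points on
a helix, forming a uniform sample of a cylinder, can have
$\Omega(n^{3/2})$ Delaunay edges.  A spanning tree has only $n-1$
edges, however, and whether the Euclidean minimum spanning tree can be
computed in close to linear time is a long-standing question
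\cite[Problem~5]{topp}.  Dimension three is the first open case.

Yao \cite{yao} gave a subquadratic algorithm in 1982.  Agarwal,
Edelsbrunner, Schwarzkopf, and Welzl \cite{aesw} reduced the expected
time in $\R^3$ to $O((n\log n)^{4/3})$ in 1991, and Chan and Zheng
\cite{cz} removed the logarithms three decades later.  The problem
belongs to a family whose complexity has been believed to be about
$n^{4/3}$ \cite{e-rel}.  Nearest neighbor searching in $\R^3$ is in a
similar state.  The known structures with space $m$ have query time
roughly $n/\sqrt m$, so they need nearly quadratic space for fast
queries, and about $\sqrt n$ query time with nearly linear space
\cite{am,clarkson,mat}.

To our knowledge, no better exponents were known for polynomially
bounded integer coordinates.  Word-RAM techniques save
sublogarithmic factors in the plane \cite{cp}.  The running times of
$(1+\eta)$-approximation algorithms contain a fixed power of $1/\eta$
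\cite{afm,chan}, and the Delaunay triangulation of a set with spread
$\Delta$ has complexity $O(\Delta^3)$ \cite{e-dense}, but these bounds
help with exact computation only on very coarse grids.  (The
\emph{spread} is the diameter divided by the closest pair distance.)

This paper removes the polynomial overhead from both problems for
integer input.  For $n$ points in $\{-U,\dots,U\}^3$ and any fixed
$\e>0$, we answer nearest neighbor queries in $O(U^\e)$ time after
$O(nU^\e)$ preprocessing (Theorem~\ref{T:nn}), and we compute a minimum
spanning tree in $O(nU^\e)$ time (Theorem~\ref{T:mst}).  If $U\le n^c$
for any constant $c$, however large, these bounds become $O(n^\e)$ and
$O(n^{1+\e})$.  We do not obtain such bounds for arbitrary real
coordinates, and our proof gives no estimate of how the hidden
constants depend on $\e$.

Our approach has two parallels in Erickson's paper \cite{e-nice}.
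His analysis of the helix rests on the observation that stretching a
cylinder along its axis multiplies every insphere determinant by the
same factor, so that one may work at whichever scale is convenient.
His upper bound shows that once the spread is bounded, contacts with
empty spheres can be controlled by charging them to surface area.  We
use rescaling in a recursion.  Every subproblem is stretched,
by its own linear map of the lifted points, until it has unit size, and
is then rounded to a grid of constant spread.  What remains is to show
that the contacts on this grid split into subproblems with very little
overlap.  Charging to area reduces this question to one critical
configuration, which we exclude by a new argument.

In Section~\ref{S:exact}, we carry out that argument for exact contacts
distributed according to a measure.  In Section~\ref{S:approx}, we
deduce a covering theorem for finite sets by compactness.  Magnifying
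an extremal piece and passing to a limit is a standard device in
fractal geometry; see, for example, Furstenberg \cite{furst}.  The
algorithms are in Section~\ref{S:alg}, which uses only
Lemma~\ref{L:scale} and Theorem~\ref{T:cover} and can be read first.

We represent both points and spheres by vectors in $\R^5$, using the
usual lifting
\begin{equation}\label{E:lift}
  |p-q|^2-t=\bigl\langle\,(|p|^2,\;p,\;1),\ (1,\;-2q,\;|q|^2-t)\,\bigr\rangle .
\end{equation}
Thus a sphere is empty if and only if its inner product with every
point is nonnegative.  We write $Q=[-1,1]^5$.  The \emph{slack} of two
sets $A,B\subset\R^5$ is
\[
  \sigma(A,B)=\sup\{\,|\ip ab| : a\in A,\ b\in B\,\},
\]
or $0$ if either set is empty.  Our algorithms run on a standard word
RAM with words of $\Omega(\log U)$ bits, where $U\ge2$.  Input points
are distinct, so $\log n=O(\log U)$.

\section{Exact Contacts}
\label{S:exact}

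A \emph{contact system} consists of compact sets $P,H\subseteq Q$, with
$\ip ph\ge0$ for all $p\in P$ and $h\in H$, and a Borel probability
measure $w$ on $P\times H$, such that $\ip ph=0$ on the support of $w$
and this support projects onto both $P$ and $H$.  The system is
\emph{diffuse} if there are constants $C,\e>0$ and finite Borel
measures $\mu$ on $P$ and $\nu$ on $H$ such that
\begin{equation}\label{E:diffuse}
  w(A\times B)\le C\,\sigma(A,B)^\e\,\bigl(\mu(A)+\nu(B)\bigr)
\end{equation}
for all Borel sets $A\subseteq P$ and $B\subseteq H$.  Informally, no
subproblem with small slack retains much of the contact of its members.
Throughout this section we assume that we are given a diffuse contact
system, and we work toward a contradiction.

We regard $P$ and $H$ as lying in separate copies of $\R^5$; their
roles are symmetric.  Define
\[
  P_h=\{p\in P:\ip ph=0\},\qquad H_p=\{h\in H:\ip ph=0\}.
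\]
These sets are analogous to Delaunay cells and Voronoi cells,
respectively.  We also define the linear subspaces
\[
  L(p)=H_p^\perp,\qquad L(h)=P_h^\perp,\qquad
  E(h)=\operatorname{span}P_h=L(h)^\perp .
\]
Clearly $p\in L(p)$, $h\in L(h)$, and $P_h=P\cap E(h)$.  If $q\in P$
lies in $L(p)$, then $H_p\subseteq H_q$.  Hence, for $p,q\in P$ and
$h,h'\in H$,
\begin{equation}\label{E:nested}
  q\in L(p)\ \Rightarrow\ L(q)\subseteq L(p),
  \qquad\quad
  h'\in L(h)\ \Rightarrow\ L(h')\subseteq L(h).
\end{equation}

We identify each subspace with its orthogonal projection matrix in
$\R^{25}$, and we give compact sets the Hausdorff metric.  The maps
$h\mapsto P_h$ and $p\mapsto H_p$ are upper semicontinuous and
therefore Borel.  The dimension of the span of a compact set is lower
semicontinuous, and the span is continuous where its dimension is
constant, so $L$ is also Borel.  Let $w_p$ denote the conditional
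distribution of $h$ given $p$, and $w_h$ that of $p$ given $h$.
`Almost every' refers to $w$ or its marginals.

\subsection{Contacts Come with Tangents}

A \emph{$j$-cell} is a half-open dyadic cube of side $2^{-j}$ in
$\R^{25}$.

\begin{lemma}\label{L:decay}
For almost every pair $(p,h)$ and all sufficiently large $j$,
\begin{equation}\label{E:decay}
  w_p\{h' : L(h')\text{ lies in the same $j$-cell as }L(h)\}\le 2^{-\e j/2}.
\end{equation}
In particular, for almost every $p$, the distribution of $L(h)$ under
$w_p$ has no atoms.  The same statements hold with $P$ and $H$
exchanged.
\end{lemma}

\begin{proof}
We consider only points $p$ in a Borel set of full measure on which
$w_p(H_p)=1$.  Let $\theta=2^{-\e j/2}$.  For each $j$-cell $c$, let
$B_c=\{h:L(h)\in c\}$ and $A_c=\{p:w_p(B_c)>\theta\}$.

Suppose $p\in A_c$ and $h\in B_c$.  There is some $h_1\in B_c\cap H_p$,
and $p$ is orthogonal to $L(h_1)$.  The projections onto $L(h)$ and
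$L(h_1)$ differ by at most $5\cdot2^{-j}$ in norm, so $h$ is within
distance $5\cdot 2^{-j}|h|$ of $L(h_1)$.  Since $|p|\,|h|\le5$, we have
$\sigma(A_c,B_c)\le25\cdot2^{-j}$.

The sets $B_c$ are disjoint, and each $p$ lies in at most $1/\theta$ of
the sets $A_c$.  By \eqref{E:diffuse}, the pairs violating
\eqref{E:decay} have measure
\[
  \sum_c w(A_c\times B_c)
  \le C(25\cdot2^{-j})^\e\bigl(\mu(P)/\theta+\nu(H)\bigr)
  =O(2^{-\e j/2}).
\]
The Borel--Cantelli lemma now gives the first claim.  If $L(h)$ is an
atom under $w_p$, then \eqref{E:decay} fails for all large $j$, which
gives the second.
\end{proof}

Call a pair $(p,h)$ \emph{regular} if $h\ne0$, $\dim L(p)=\dim L(h)=2$,
and $L(p)\subset E(h)$.  In the language of spheres, regularity says
that $h$ touches the point set along a circle, whose tangent line at
$p$ is determined by $p$ alone.  The next proof uses qualitative
forms of area charging, which are classical in convexity \cite{ak}.

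\begin{lemma}\label{L:regular}
Almost every pair is regular.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:decay}, $L(p)$ and $L(h)$ almost surely avoid any fixed
countable family of subspaces.  In particular, $h\ne0$ almost surely.

Only countably many subspaces of dimension at least $4$ occur as
$E(h)$.  This is trivial if $P$ does not span $\R^5$.  Otherwise, each
hyperplane $E(h)$ supports the convex body
$\operatorname{conv}(P\cup\{0\})$ and contains a piece of its boundary
with positive area.  Different pieces overlap in area zero, and the
total area is finite.  Thus $\dim E(h)\le3$ almost surely.

Let $F_h$ be the closed convex cone generated by $P_h$.  Every vector
in $H$ is nonnegative on $F_h$, so it vanishes at $p\in P_h$ if and
only if it vanishes on the smallest face of $F_h$ containing $p$.
Therefore $L(p)$ depends only on that face.  By Lemma~\ref{L:decay},
for almost every $h$, the points $p$ whose smallest faces belong to any
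given countable family have $w_h$-measure zero.  A cone of dimension at
most $2$ has finitely many faces, so $\dim E(h)=3$ almost surely.
Hence $\dim L(h)=2$, and symmetrically $\dim L(p)=2$, almost surely.

All but countably many faces of a three-dimensional closed convex cone
are rays that lie in exactly one supporting plane.  Indeed, if the cone
contains a line, it has finitely many faces.  Otherwise it is the cone
over a planar convex body, whose edges can be charged to its perimeter
and whose corners can be charged to its total turning angle.  So almost
surely, $F_h$ has a unique supporting plane $T\subset E(h)$ at $p$.
Every vector in $H_p$ is nonnegative on $F_h$ and zero at $p$, and must
therefore vanish on $T$.  Thus $T\subseteq L(p)$.  Both spaces have
dimension $2$, so $L(p)=T\subset E(h)$.
\end{proof}

\subsection{Tangents Trace Convex Curves}

By the previous two lemmas and Lusin's theorem, there are a compact set
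$G$ of regular pairs with $w(G)>0$ and an integer $j_0$, such that
\eqref{E:decay} holds on $G$ for all $j\ge j_0$, and such that $P_h$,
$L(p)$, and $L(h)$ are continuous on $G$.  The sets $P_h$ and $H_p$
keep their original meanings.

Fix a pair $(p_0,h_0)$ in the support of $w|_G$ and a point
$o\in P_{h_0}\setminus L(p_0)$.  Choose orthonormal coordinates
$r=(\bar r,u,v)\in\R^3\times\R\times\R$ in which $E(h_0)$ is the
subspace $u=v=0$ and $h_0$ lies on the positive $v$-axis.  Replace $G$
by its intersection with a small closed ball around $(p_0,h_0)$.  We
still have $w(G)>0$, and by continuity, every $(p,h)\in G$ has the
following properties.
\begin{itemize}
\item[(a)] $E(h)$ is the graph of a linear map $M_h\colon\R^3\to\R^2$.
\item[(b)] The last coordinate $\kappa_h$ of $h$ is positive.  Since
  $h\perp E(h)$, there is a number $b(h)$ such that
  \[
    \ip rh=\kappa_h\,\lambda_h\bigl((u,v)-M_h\bar r\bigr),
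    \qquad\text{where }\lambda_h(u,v)=v-b(h)\,u .
  \]
\item[(c)] The projection of $L(p)$ to $\R^3$ is a plane that misses
  $\bar o$.  Let $\ell_p$ be the linear function on $\R^3$ that
  vanishes on this plane and equals $1$ at $\bar o$.  We abbreviate
  $\ell_p(\bar r)$ to $\ell_p(r)$.
\item[(d)] $\ell_p$ is positive at some point of $P_h$, namely one
  close to $o$.
\end{itemize}
The quantities $M_h$, $b(h)$, and $\ell_p$ are continuous, and hence
bounded, on $G$.

Since $E(h)\not\subseteq L(p)$, some vector in $H_p$ is not identically
zero on $E(h)$.  As a function on $E(h)$, it has the same kernel $L(p)$
as $\ell_p$, and it is nonnegative on $P_h$.  By (d), it is a positive
multiple of $\ell_p$.  So for all $(p,h)\in G$ and $r\in P_h$,
\begin{equation}\label{E:pos}
  \ell_p(r)\ge0,\quad\text{with equality if and only if } r\in L(p).
\end{equation}

We now associate with $h$ the point $c(h)=(x(h),y(h))=M_h\bar o$ in the
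plane, and the line through $c(h)$ with slope $b(h)$.  The height of
the point of $h$ above the line of $h'$ is
\[
  D(h,h')=\lambda_{h'}\bigl(c(h)-c(h')\bigr)
         =y(h)-y(h')-b(h')\bigl(x(h)-x(h')\bigr).
\]
If $b(h)\neq b(h')$, the signed horizontal distance from $c(h)$ to the
intersection of the two lines is
\[
  a(h,h')=\frac{D(h,h')}{b(h')-b(h)} .
\]
The next lemma shows that for fixed $p$, these points and lines are
points and tangents of a convex curve.

\begin{lemma}\label{L:curve}
Let $(p,h),(p,h')\in G$.  Then $D(h,h')\ge0$, and for all $r$,
\begin{equation}\label{E:rankone}
  (M_{h}-M_{h'})\,\bar r=\ell_p(r)\,\bigl(c(h)-c(h')\bigr).
\end{equation}
If $x(h)=x(h')$, then $P_h=P_{h'}$.  Otherwise, the numbers
$x(h')-x(h)$, $b(h')-b(h)$, and $a(h,h')$ are nonzero and have the same
sign, and
\begin{equation}\label{E:legs}
  |a(h,h')|+|a(h',h)|=|x(h')-x(h)| .
\end{equation}
\end{lemma}

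\begin{proof}
Both $E(h)$ and $E(h')$ contain $L(p)$, so $M_h$ and $M_{h'}$ agree on
the kernel of $\ell_p$.  This proves \eqref{E:rankone}.  For
$r\in P_h$, property (b) now gives
$\ip r{h'}=\kappa_{h'}\,\ell_p(r)\,D(h,h')$.  By (d), we have
$D(h,h')\ge0$, and symmetrically $D(h',h)\ge0$.  Moreover,
\[
  D(h,h')+D(h',h)=\bigl(b(h')-b(h)\bigr)\bigl(x(h')-x(h)\bigr).
\]
If $x(h)=x(h')$, both heights are zero.  If either height is zero, say
$D(h,h')$, then $h'$ vanishes on $P_h$, so $L(h')=L(h)$ by
\eqref{E:nested}; it follows that $P_h=P_{h'}$ and $x(h)=x(h')$.  Thus,
when $x(h)\ne x(h')$, both heights are positive, and the remaining
claims follow from the displayed identity.
\end{proof}

For each integer $j\ge0$ and sign $s\in\{+1,-1\}$, let $S_j^s$ be the
set of pairs $(p,h)\in G$ that have a \emph{witness} $h'$ satisfying
\[
  (p,h')\in G,\qquad 0<|x(h')-x(h)|\le2^{-j},\qquad
  s\cdot a(h,h')>2^{-j-2}.
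\]
This set is a projection of a countable union of compact sets, so it is
Borel.  Let $S_j=S_j^{+1}\cup S_j^{-1}$, and let $\omega$ be the
probability measure $w|_G/w(G)$.

\begin{lemma}\label{L:scales}
$\limsup_{j\to\infty}\omega(S_j)>0$.
\end{lemma}

\begin{proof}
Draw $(p,h)$ from $\omega$, and let $I_j$ be the half-open dyadic
interval of length $2^{-j}$ that contains $x(h)$.  We estimate the
conditional entropy $\Ent(I_j\mid p)$, in bits, in two ways.

If $(p,h),(p,h')\in G$, the inequalities $D(h,h')\ge0$ and
$D(h',h)\ge0$ imply that $|y(h)-y(h')|=O(|x(h)-x(h')|)$.  By
\eqref{E:rankone}, the same bound holds for $\|M_h-M_{h'}\|$.  It also
holds for the distance between $L(h)$ and $L(h')$, since $L(h)$ is a
smooth function of $M_h$.  So once $p$ and $I_j$ are fixed, $L(h)$ is
confined to $O(1)$ $j$-cells.  By \eqref{E:decay}, for $j\ge j_0$, each
value of $I_j$ has conditional probability
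\[
  O(2^{-\e j/2})\big/\,w_p\{h:(p,h)\in G\}
\]
given $p$.  The denominator is positive $\omega$-almost surely and does
not depend on $j$.  Fatou's lemma implies that
\begin{equation}\label{E:entropy}
  \liminf_{j\to\infty}\ \Ent(I_j\mid p)/j\ \ge\ \e/2 .
\end{equation}

Now suppose that $\omega(S_j)\to0$.  Fix an integer $m>4/\e$, and let
$T_j=S_j\cup\dots\cup S_{j+m-1}$.  If $(p,h),(p,h')\in G$ and
$2^{-i-1}<|x(h)-x(h')|\le2^{-i}$, then \eqref{E:legs} puts at least one
of these two pairs in $S_i$.  So for fixed $p$ and $I_j$, the values
$x(h)$ of all pairs outside $T_j$ lie within $2^{-j-m}$ of each other,
and they give at most two values of $I_{j+m}$.  Pairs inside $T_j$ give
at most $2^m$ values.  Spending one bit to say whether $(p,h)\in T_j$,
we obtain
\[
  \Ent(I_{j+m}\mid I_j,p)\le2+m\,\omega(T_j)=2+o(1).
\]
By the chain rule, $\limsup_j\Ent(I_j\mid p)/j\le2/m<\e/2$,
contradicting \eqref{E:entropy}.
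\end{proof}

\subsection{Two Curves Are One Too Many}

Two points $p$ and $q$ in contact with the same $h$ define two convex
curves through $c(h)$.  We show that these curves cannot keep turning
at the same scales.

\begin{lemma}\label{L:clash}
Suppose $(p,h)$ and $(q,h)$ both lie in $S_j^s$, with witnesses $h'$
and $h''$ respectively, and that $|b(h')-b(h)|\le|b(h'')-b(h)|$.  Then
$\ell_p(r)\le4\,\ell_q(r)$ for every $r\in P_{h'}$.
\end{lemma}

\begin{proof}
Write $b,b',b''$ for $b(h),b(h'),b(h'')$, and similarly for $c$ and
$x$.  Let $a'=|a(h,h')|$ and $a''=|a(h,h'')|$.  By \eqref{E:legs}, both
numbers lie in $(2^{-j-2},2^{-j}]$, and $a'\le|x'-x|$.

Let $r\in P_{h'}$.  Applying (b), and then \eqref{E:rankone} once for
$p$ and once for $q$, we find that
\[
  0\le\frac{\ip r{h''}}{\kappa_{h''}}
   =\lambda_{h''}\bigl((M_{h'}-M_{h''})\bar r\bigr)
   =\ell_p(r)\,\lambda_{h''}(c'-c)+\ell_q(r)\,\lambda_{h''}(c-c'').
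\]
The second coefficient is $\lambda_{h''}(c-c'')=D(h,h'')=a''\,|b''-b|$.
To bound the first, note that $x'-x$, $b'-b$, and $b''-b$ all have sign
$s$, and that $b''-b'$ has sign $s$ or is zero.  Therefore
\begin{align*}
  \lambda_{h''}(c'-c)&=-D(h,h')-(b''-b')(x'-x)\\
    &\le-a'\,|b'-b|-a'\,|b''-b'|\;=\;-a'\,|b''-b| .
\end{align*}
Since $\ell_p(r)\ge0$ by \eqref{E:pos}, and $b''\ne b$, we conclude
that $a'\ell_p(r)\le a''\ell_q(r)$.  In particular $\ell_q(r)\ge0$, and
the lemma follows from $a''<4a'$.
\end{proof}

\begin{theorem}\label{T:nodiffuse}
No contact system in $\R^5$ is diffuse.
\end{theorem}

\begin{proof}
Given a diffuse system, Lemma~\ref{L:scales} provides a sign $s$ and a
constant $\gamma>0$ such that $\omega(S_j^s)\ge\gamma$ for infinitely
many $j$.  Draw $h$ from its marginal under $\omega$, and then draw $p$
and $q$ independently from the conditional distribution of $\omega$
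given $h$.  For each such $j$, the Cauchy--Schwarz inequality implies
that $(p,h)$ and $(q,h)$ both lie in $S_j^s$ with probability at least
$\gamma^2$.  So with probability at least $\gamma^2$, this happens for
infinitely many $j$.  The conditional distribution is absolutely
continuous with respect to $w_h$, so Lemma~\ref{L:decay} also implies
that $L(p)\ne L(q)$ almost surely.  Fix a triple $(p,q,h)$ with both
properties.

Exchanging $p$ and $q$ if necessary, we can apply Lemma~\ref{L:clash}
for infinitely many $j$, with witnesses $h'_j$ for $(p,h)$.  Because
$G$ is compact, a subsequence of these witnesses converges to some
$h^*$ with $(p,h^*)\in G$ and $x(h^*)=x(h)$.  Along this subsequence,
$P_{h'_j}$ converges to $P_{h^*}$, which equals $P_h$ by
Lemma~\ref{L:curve}.  Since $q\in P_h$, there are points
$r_j\in P_{h'_j}$ converging to $q$.  The inequalities
$\ell_p(r_j)\le4\ell_q(r_j)$ give $\ell_p(q)\le4\ell_q(q)=0$.  By
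\eqref{E:pos}, we have $q\in L(p)$.  But then \eqref{E:nested} implies
$L(q)=L(p)$, a contradiction.
\end{proof}

\section{Approximate Contacts}
\label{S:approx}

Let $0<\delta<1$.  Two nonempty finite sets $X,Y\subset Q$ are
\emph{$\delta$-compatible} if $\ip xy\ge-\delta$ for all $x\in X$ and
$y\in Y$.  A \emph{contact} is a pair $(x,y)\in X\times Y$ with
$|\ip xy|\le\delta$.  A \emph{block} is a nonempty product
$A\times B\subseteq X\times Y$ with $\sigma(A,B)\le2\delta$; it
\emph{uses} the elements of $A$ and of $B$.  A \emph{cover} is a family
of blocks whose union contains every contact, and its \emph{load} is
the largest number of blocks that use any one element of $X$ or of $Y$.
A \emph{fractional cover} gives the blocks nonnegative weights, so that
the blocks containing each contact have total weight at least $1$.  Its
load is the largest total weight of the blocks using one element.

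\subsection{Rescaling Is Free}

The following lemma plays the role of changing the pitch of Erickson's
helix.  It is a standard construction of an approximate Auerbach basis,
also called a barycentric spanner \cite{awk}.

\begin{lemma}\label{L:scale}
Given a finite set $A\subset\R^5$, we can compute linearly independent
vectors $a_1,\dots,a_k\in A$ and a map $\varphi\colon A\to Q$ with the
following property, using $O(|A|)$ arithmetic operations.  For any
$b\in\R^5$ and $s>0$, let $\psi_s(b)\in\R^5$ be the vector
$(\ip{a_1}b,\dots,\ip{a_k}b)/s$, padded with zeros.  Then
\[
  \ip ab=16s\,\ip{\varphi(a)}{\psi_s(b)}\qquad\text{for all }a\in A.
\]
Moreover, $\psi_s(b)\in Q$ whenever $s\ge\max_i|\ip{a_i}b|$.
\end{lemma}

\begin{proof}
Let $a_i$ be an element of $A$ farthest from the span of
$a_1,\dots,a_{i-1}$, stopping when that span contains $A$.  Let
$a_1^*,\dots,a_k^*$ be the unnormalized Gram--Schmidt vectors.  By the
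choice of $a_i$, the coefficient of $a_i^*$ in any element of $A$ has
absolute value at most $1$.  So if $a=\sum_i t_ia_i$ is in $A$, then
$|t_i|\le1+\sum_{j>i}|t_j|$, and thus $|t_i|\le2^{k-i}\le16$.  Let
$\varphi(a)=(t_1,\dots,t_k)/16$, padded with zeros.
\end{proof}

\subsection{Covering Is Cheap}

\begin{lemma}\label{L:frac}
For any $\e>0$ and all sufficiently small $\delta$, depending only on
$\e$, any two $\delta$-compatible sets have a fractional cover with
load at most $\delta^{-2\e}$.
\end{lemma}

\begin{proof}
Suppose there is a sequence of counterexamples $X,Y$ with $\delta\to0$.
We will construct a diffuse contact system.

Consider one counterexample.  Single contacts are blocks, so fractional
covers exist.  By linear programming duality, there are nonnegative
weights $w$ on the contacts, $\mu$ on $X$, and $\nu$ on $Y$, such that
$\mu(X)+\nu(Y)=1$, $w(X\times Y)>\delta^{-2\e}$, and
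$w(A\times B)\le\mu(A)+\nu(B)$ for every block $A\times B$.  For
arbitrary subsets $A\subseteq X$ and $B\subseteq Y$, define
\[
  d(A,B)=\frac{w(A\times B)}{\mu(A)+\nu(B)},\qquad
  \hat\sigma(A,B)=\max\{\sigma(A,B),\delta\}.
\]
If the denominator is zero, so is the numerator, and we set $d(A,B)=0$.

We first claim that
\begin{equation}\label{E:crude}
  d(A,B)\le\lceil160\,\hat\sigma(A,B)/\delta\rceil^5 .
\end{equation}
Apply Lemma~\ref{L:scale} to $A$ with $s=\hat\sigma(A,B)$, and
partition $Q$ into $\lceil160s/\delta\rceil^5$ cubes of side at most
$\delta/(80s)$.  Their preimages under $\varphi$ partition $A$ into
sets $A_i$, such that $|\ip{x-x'}y|\le\delta$ for all $x,x'\in A_i$ and
$y\in B$.  Let $B_i$ consist of the elements of $B$ that are in contact
with some element of $A_i$.  The nonempty products $A_i\times B_i$ are
blocks, and they contain every contact in $A\times B$.  Summing their
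constraints proves \eqref{E:crude}.

Now choose $A_0$ and $B_0$ to maximize $d(A,B)/\hat\sigma(A,B)^\e$, and
write $\hat\sigma(A_0,B_0)=N\delta$.  Comparing with $(X,Y)$, whose
slack is at most $5$, we get
\[
  \frac{\delta^{-2\e}}{5^\e}\le\frac{d(A_0,B_0)}{(N\delta)^\e}
  \le\frac{\lceil160N\rceil^5}{\delta^\e}.
\]
Thus $N\to\infty$ as $\delta\to0$.

Next we magnify this extremal pair.  Restrict the three weight
functions to $A_0$ and $B_0$, divide $w$ by $w(A_0\times B_0)$, and
divide $\mu$ and $\nu$ by $\mu(A_0)+\nu(B_0)$.  Apply
Lemma~\ref{L:scale} to $A_0$ with $s=N\delta$, and push the weights
forward by $\varphi$ and $\psi_s$.  We obtain a probability measure
$w_\delta$ on $Q\times Q$ and measures $\mu_\delta,\nu_\delta$ on $Q$
of mass at most $1$.  By the maximality of $(A_0,B_0)$, all sets
$A,B\subseteq Q$ satisfy
\begin{equation}\label{E:prelimit}
  w_\delta(A\times B)\le\max\{16\,\sigma(A,B),\,1/N\}^\e\,
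     \bigl(\mu_\delta(A)+\nu_\delta(B)\bigr).
\end{equation}
Any pairs $(p,h)$ and $(p',h')$ in the support of $w_\delta$ satisfy
$|\ip ph|\le1/N$ and $\ip p{h'}\ge-1/N$.

Pass to a subsequence along which the three measures converge weakly to
$w_*$, $\mu_*$, and $\nu_*$.  Let $P$ and $H$ be the projections of the
support of $w_*$.  Every point in this support is a limit of points in
the supports of the $w_\delta$, so $(P,H,w_*)$ is a contact system.

Let $A,B\subseteq Q$ be compact, and let $A_t$ and $B_t$ be their
closed $t$-neighborhoods in $Q$.  The set $A_t\times B_t$ contains a
relatively open neighborhood of $A\times B$, so the portmanteau theorem
and \eqref{E:prelimit} give
\[
  w_*(A\times B)\le\liminf_{\delta\to0}w_\delta(A_t\times B_t)
  \le\bigl(16\,\sigma(A_t,B_t)\bigr)^\e\bigl(\mu_*(A_t)+\nu_*(B_t)\bigr).
\]
Letting $t\to0$ proves \eqref{E:diffuse} for compact sets, with
$C=16^\e$.  It follows for Borel sets by inner regularity, since any
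compact subset of $A\times B$ lies in the product of its two
projections.  So the system is diffuse, contradicting
Theorem~\ref{T:nodiffuse}.
\end{proof}

\begin{theorem}\label{T:cover}
For any $\e>0$ and all sufficiently small $\delta$, any two
$\delta$-compatible subsets of the grid
$\Gamma_\delta=Q\cap(\delta/5)\Z^5$ have a cover with load at most
$\delta^{-\e}$.
\end{theorem}

\begin{proof}
We use randomized rounding.  By Lemma~\ref{L:frac}, there is a
fractional cover with load at most $k=\delta^{-\e/2}$.  Let
$T=\ln(4|X||Y|)=O(\log(1/\delta))$, and select each block of weight $z$
independently with probability $\min\{1,Tz\}$.  Each contact is missed
with probability at most $e^{-T}$.  Each element is used at most $Tk$
times in expectation, so by Chernoff's bound, it is used more than
$6Tk$ times with probability at most $2^{-6Tk}\le e^{-T}$.  There are
at most $3|X||Y|$ of these bad events, so some outcome avoids them all.
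Finally, $6Tk\le\delta^{-\e}$ when $\delta$ is small.
\end{proof}

\subsection{One More Dimension Is Bad}

Our argument needs the ambient dimension to be five, because
Lemma~\ref{L:regular} identifies $L(p)$ with a tangent plane by
counting dimensions.  The restriction is unavoidable.  The following
example uses the same lifting as Erickson's lower bound for
five-dimensional halfspace emptiness \cite{e-half}.

\begin{theorem}\label{T:six}
For arbitrarily small $\delta$, there are $\delta$-compatible sets in
$[-1,1]^6$ for which every fractional cover has load
$\Omega(\delta^{-1/8})$.
\end{theorem}

\begin{proof}
Take the integer points $(i,j)$ with $1\le i\le m$ and $1\le j\le2m^2$,
and the lines $j=si+t$ with integers $1\le s\le m$ and $1\le t\le m^2$.
These $3m^3$ objects have $m^4$ incidences.  We have
\[
  (j-si-t)^2=\bigl\langle(j^2,i^2,1,ij,j,i),\ (1,s^2,t^2,-2s,-2t,2st)\bigr\rangle .
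\]
Divide both vectors by $4m^4$, and let $\delta=1/(33m^8)$.  The
contacts are exactly the incidences, and every other inner product
exceeds $2\delta$.  Two lines share at most one point, so every block
has a side of size one, and thus contains fewer contacts than it uses
elements.  The average load is therefore at least $m^4/(3m^3)=m/3$.
\end{proof}

\section{Algorithms}
\label{S:alg}

\subsection{Searching Is Fast}

\begin{lemma}\label{L:ds}
For any fixed $\e>0$, a set of $n$ vectors in $\{-U,\dots,U\}^5$ can be
preprocessed in $O(nU^\e)$ time and space, so that given any
$b\in\{-U,\dots,U\}^5$, we can find a stored vector $a$ with
$\ip ab<0$, or report that there is none, in $O(U^\e)$ time.
\end{lemma}

\begin{proof}
Fix a constant $\delta\le48^{-2}$, with $1/\delta$ an integer, for
which Theorem~\ref{T:cover} holds.  For $z\in Q$, let $[z]$ denote a
nearest point of $\Gamma_\delta$.  Rounding changes each coordinate by
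at most $\delta/10$, so
$|\ip{[z]}{[z']}-\ip z{z'}|\le\delta$ for all $z,z'\in Q$.  For each
nonempty $X\subseteq\Gamma_\delta$, let
\[
  Y(X)=\{y\in\Gamma_\delta:\ip xy\ge-\delta\text{ for all }x\in X\},
\]
and fix a cover for $X$ and $Y(X)$ with load at most $K=\delta^{-\e}$.
These covers form a table of constant size, independent of the input.
(A suitable $\delta$ and its table can be found from a rational $\e$ by
exhaustive search.)

The data structure is a tree whose depth $\tau$ is the smallest integer
with $5U^2\delta^{\tau/2}<1$.  Each node represents a nonempty subset
$A$ of the input, and the root represents the whole input.  At each
node, we apply Lemma~\ref{L:scale} to $A$.  We store the basis
$a_1,\dots,a_k$, the set $X=\{[\varphi(a)]:a\in A\}$, and one
representative in $A$ for each point of $X$.  A node of depth less than
$\tau$ has one child for each block $X_i\times Y_i$ in the cover for
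$X$, representing the set $\{a\in A:[\varphi(a)]\in X_i\}$.

A query $b$ starts at the root and does the following at each node that
it visits.
\begin{enumerate}
\item Compute $s=\max_i|\ip{a_i}b|$, with $s=0$ if the basis is empty.
  If $s=0$, return from this node.  Otherwise, let $y=[\psi_s(b)]$.
\item If $\ip xy<-\delta$ for some $x\in X$, output the representative
  of $x$ and halt.
\item Otherwise, $y\in Y(X)$.  Visit every child whose block has
  $y\in Y_i$.
\end{enumerate}

If the query enters a child, then every $a$ in that child satisfies
$|\ip{\varphi(a)}{\psi_s(b)}|\le3\delta$, and hence
$|\ip ab|\le48\delta s\le\sqrt\delta\,s$.  The basis of the child
consists of such vectors, so $s$ shrinks by at least this factor at
each level.  At the root, $s\le5U^2$.  Since $s$ is always an integer,
it is zero at depth $\tau$, and the query never needs a missing child.

Any vector $a$ output in step 2 has $\ip ab<0$, because the rounding
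error is at most $\delta$.  Conversely, suppose a visited node contains
a vector $a$ with $\ip ab<0$.  Then $s\ne0$, and $x=[\varphi(a)]$
satisfies $\ip xy<\delta$.  Either the query halts in step 2, or
$(x,y)$ is a contact.  In the latter case, some block contains $(x,y)$,
so the query visits a child containing $a$ unless it finds another
answer first.  This cannot continue to depth $\tau$, so the query finds
an answer.

At depth $t$, each input vector belongs to at most $K^t$ nodes, and
each query visits at most $K^t$ nodes.  We have
\[
  \sum_{t\le\tau}K^t=O(\delta^{-\e\tau})=O(U^{4\e}).
\]
Building a node takes $O(|A|)$ operations, and visiting it takes
$O(1)$.  Every node works directly with the original integer vectors,
so all numbers are rationals with $O(\log U)$ bits.  Replacing $\e$ by
$\e/4$ completes the proof.
\end{proof}

In particular, Lemma~\ref{L:ds} answers halfspace emptiness queries for
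integer points and halfspaces in~$\R^4$.

\begin{theorem}\label{T:nn}
For any fixed $\e>0$, a set of $n$ points in $\{-U,\dots,U\}^3$ can be
preprocessed deterministically in $O(nU^\e)$ time and space, so that an
exact nearest or farthest neighbor of any query point in
$\{-U,\dots,U\}^3$ can be found in $O(U^\e)$ worst-case time.
\end{theorem}

\begin{proof}
Store the lifted points from \eqref{E:lift}, whose coordinates are
$O(U^2)$, in the structure of Lemma~\ref{L:ds} with exponent $\e/3$.
For a query point $q$ and an integer $t=O(U^2)$, one search finds a
point $p$ with $|p-q|^2<t$ if there is one.  Binary search on $t$ finds
a nearest neighbor using $O(\log U)$ searches.  For farthest neighbors,
negate the query vector.
\end{proof}

\begin{corollary}
For any fixed $\e>0$, the bichromatic closest pair and the Hausdorff
distance of two sets of $n$ points in $\{-U,\dots,U\}^3$ can be
computed in $O(nU^\e)$ time.
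\end{corollary}

\subsection{So Is Spanning}

The last step is a standard reduction; see also \cite{aesw,yao}.

\begin{theorem}\label{T:mst}
For any fixed $\e>0$, a Euclidean minimum spanning tree of $n$ points
in $\{-U,\dots,U\}^3$ can be computed deterministically in $O(nU^\e)$
time.  In particular, if $U=n^{O(1)}$, it can be computed in
$O(n^{1+\e})$ time.
\end{theorem}

\begin{proof}
We run Bor\r{u}vka's algorithm.  In each round, number the components
of the current forest in binary.  For each bit position, split the
points into two sets according to that bit, build the structure of
Theorem~\ref{T:nn} on each set, and query it with the points of the
other set.  Any two components differ in some bit, so we learn a
shortest edge leaving each component.

Direct each of these edges away from the component that chose it, and
discard one edge from each directed cycle, including cycles of length
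two.  The remaining edges form rooted trees on the components.  Add
them in order from the roots outward.  When an edge is added, the
component that chose it has not yet been merged with any other, so the
edge is safe by the cut property, even if there are ties.

Each round at least halves the number of components.  Altogether we
build $O(\log^2n)$ structures and make $O(n\log^2n)$ queries.  Since
$\log n=O(\log U)$, the logarithms are absorbed by using a smaller
exponent in Theorem~\ref{T:nn}.
\end{proof}

For real coordinates, we obtain a bound in terms of the spread, on a
real RAM that can round numbers to integers.

\begin{corollary}
Let $S$ be a set of $n$ points in $\R^3$ with spread $\Delta$ and
closest pair distance $\rho$, and let $0<\eta\le1$.  For any fixed
$\e>0$, a spanning tree of $S$ at most $1+\eta$ times as long as the
minimum can be computed in $O(n(\Delta/\eta)^\e)$ time.  If any two
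unequal distances in $S$ differ by more than $\eta\rho$, this tree is
exactly minimum.
\end{corollary}

\begin{proof}
Compute $\rho$ in $O(n\log n)$ time, which is within the bound because
$n=O(\Delta^3)$.  Round $S$ to a grid with spacing $\eta\rho/10$, and
apply Theorem~\ref{T:mst} with $U=O(\Delta/\eta)$.  Each distance
changes by at most $\eta\rho/5$, and $(1+\eta/5)/(1-\eta/5)\le1+\eta$.
Under the additional hypothesis, rounding preserves every strict
inequality between distances.
\end{proof}

\section{Conclusions}

We have shown that for three-dimensional points with $O(\log n)$-bit
coordinates, minimum spanning trees can be computed in $O(n^{1+\e})$
time, and nearest neighbors can be found in $O(n^\e)$ time with
$O(n^{1+\e})$ space, however complicated the Delaunay triangulation may
be.

The main remaining problem is to remove the dependence on $U$.  Our
recursion makes progress by shrinking inner products, and with
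arbitrary real coordinates it need not stop after $O(\log n)$ levels.
Is there an almost-linear algorithm on the real RAM?

Because Lemma~\ref{L:frac} is proved by compactness, we do not know how
small $\delta$ must be, and our algorithms are not practical.  An
explicit construction of the covers would be valuable.  Can the load
always be made polylogarithmic in $1/\delta$?

Finally, the $O(n^{4/3})$ bound for minimum spanning trees also holds
in $\R^4$ \cite{cz}.  Points and spheres in $\R^4$ lift to $\R^6$,
where Theorem~\ref{T:six} rules out a general covering theorem.  Is
four the first dimension in which the problem is really hard?

\begin{thebibliography}{99}\small

\bibitem{aesw} P.~K. Agarwal, H.~Edelsbrunner, O.~Schwarzkopf, and
E.~Welzl. Euclidean minimum spanning trees and bichromatic closest
pairs. \emph{Discrete Comput. Geom.} 6:407--422, 1991.

\bibitem{am} P.~K. Agarwal and J.~Matou\v{s}ek. Ray shooting and
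parametric search. \emph{SIAM J. Comput.} 22:794--806, 1993.

\bibitem{ak} R.~D. Anderson and V.~L. Klee. Convex functions and upper
semi-continuous collections. \emph{Duke Math. J.} 19:349--357, 1952.

\bibitem{afm} S.~Arya, G.~D. da~Fonseca, and D.~M. Mount. Near-optimal
$\e$-kernel construction and related problems. \emph{Proc. 33rd Sympos.
Comput. Geom.}, 2017.

\bibitem{awk} B.~Awerbuch and R.~Kleinberg. Online linear optimization
and adaptive routing. \emph{J. Comput. System Sci.} 74:97--114, 2008.

\bibitem{chan} T.~M. Chan. Applications of Chebyshev polynomials to
low-dimensional computational geometry. \emph{Proc. 33rd Sympos.
Comput. Geom.}, 2017.

\bibitem{cp} T.~M. Chan and M.~P\u{a}tra\c{s}cu. Transdichotomous
results in computational geometry, I: Point location in sublogarithmic
time. \emph{SIAM J. Comput.} 39:703--729, 2009.

\bibitem{cz} T.~M. Chan and D.~W. Zheng. Hopcroft's problem, log-star
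shaving, 2D fractional cascading, and decision trees. \emph{Proc. 33rd
ACM-SIAM Sympos. Discrete Algorithms}, 2022.

\bibitem{clarkson} K.~L. Clarkson. A randomized algorithm for
closest-point queries. \emph{SIAM J. Comput.} 17:830--847, 1988.

\bibitem{topp} E.~D. Demaine, J.~S.~B. Mitchell, and J.~O'Rourke,
editors. \emph{The Open Problems Project}.

\bibitem{e-rel} J.~Erickson. On the relative complexities of some
geometric problems. \emph{Proc. 7th Canad. Conf. Comput. Geom.}, 1995.

\bibitem{e-half} J.~Erickson. New lower bounds for halfspace emptiness.
\emph{Proc. 37th IEEE Sympos. Found. Comput. Sci.}, 1996.

\bibitem{e-nice} J.~Erickson. Nice point sets can have nasty Delaunay
triangulations. \emph{Proc. 17th Sympos. Comput. Geom.}, 2001.
arXiv:cs/0103017.

\bibitem{e-dense} J.~Erickson. Dense point sets have sparse Delaunay
triangulations. \emph{Discrete Comput. Geom.} 33:83--115, 2005.
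arXiv:cs/0110030.

\bibitem{furst} H.~Furstenberg. Ergodic fractal measures and dimension
conservation. \emph{Ergodic Theory Dynam. Systems} 28:405--422, 2008.

\bibitem{mat} J.~Matou\v{s}ek. Reporting points in halfspaces.
\emph{Comput. Geom. Theory Appl.} 2:169--186, 1992.

\bibitem{sh} M.~I. Shamos and D.~Hoey. Closest-point problems.
\emph{Proc. 16th IEEE Sympos. Found. Comput. Sci.}, 1975.

\bibitem{yao} A.~C. Yao. On constructing minimum spanning trees in
$k$-dimensional spaces and related problems. \emph{SIAM J. Comput.}
11:721--736, 1982.

\end{thebibliography}

\end{document}
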